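\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\WW}{\mathcal W}
\newcommand{\s}{\mathbf s}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vt}{\vartheta}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Chiral mutations and deformed W--algebras]{Chiral cluster mutations and deformations of W--algebras for positive braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a deformed W--algebra to every complex simple Lie algebra and every positive braid word a power of which is divisible by the Garside element. Coxeter words give the screening operators of Frenkel and Reshetikhin. Other words correspond to transversal slices of the kind introduced by Sevostyanov and by He and Lusztig, including slices to all distinguished unipotent classes. We prove that the algebra is freely generated by one field for each letter of the word. These fields are finite sums of vertex operators and their derivatives, and as $q\to1$ they become the coordinates of a difference Drinfeld--Sokolov gauge. The proof rests on a Laurent phenomenon for chiral cluster seeds, which we establish by showing that the joint kernel of the screening operators is invariant under mutations.
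\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $G$ be a simply connected complex simple group with Lie algebra $\g$, simple root subgroups $x_i(c)$ and standard representatives $\dot s_i$ of the simple reflections. For a word $\beta=(j_1,\dots,j_L)$ consider the products
\begin{equation}\label{slice}
x_{j_1}(c_1)\dot s_{j_1}\cdots x_{j_L}(c_L)\dot s_{j_L},\qquad c_1,\dots,c_L\in\C .
\end{equation}
If $\beta$ is a Coxeter word they form Steinberg's cross--section of the regular conjugacy classes \cite{St}. Sevostyanov \cite{Se2} and He and Lusztig \cite{HL} obtained transversal slices from other elements of the Weyl group, and the finite q-W--algebras of \cite{Se2} are quantizations of such slices. The condition on which \cite{HL} is based is that some power of $\beta$ be divisible, in the positive braid monoid, by the lift of the longest element $w_0$ (see also \cite{Ma}). We call such a word, reduced or not, a \emph{Garside word}. By \cite{GM} every elliptic conjugacy class of the Weyl group contains an element of minimal length whose reduced words are Garside. Lusztig \cite{Lu} attaches to this class a unipotent class whose centralizer has dimension $L$, and all distinguished unipotent classes arise in this way.

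Steinberg's cross--section has an affine counterpart. Loops with values in it are normal forms of $p$--difference operators, and they are the outcome of the difference Drinfeld--Sokolov reduction of \cite{FRS,SS}. On the quantum side there are the deformed Virasoro algebra \cite{SKAO}, the algebras $W_{q,t}(\g)$ which Frenkel and Reshetikhin \cite{FR} defined by screening operators, and the algebras which Sevostyanov \cite{Se1} defined by reduction of affine quantum groups. Generating fields of $W_{q,t}(\g)$ were constructed in many cases in \cite{FR,BP,KP,As}.

All these constructions belong to the Coxeter element, that is, to the principal nilpotent element. Ordinary W--algebras, however, exist for all nilpotent elements. Apart from the affine quantum groups themselves, the non--principal deformations that we know from the literature are of type $A$: the rectangular ones \cite{Ne} and the subregular ones \cite{Ha,FJM2,BBF}. In this paper we construct the affine quantum counterpart of (\ref{slice}) for every $\g$ and every Garside word.

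We define a space of fields $\WW_\beta$ by $L$ screening conditions on $L$ free bosons depending on two parameters $q$ and $p$. We prove that $\WW_\beta$ contains distinguished fields $T_1(z),\dots,T_L(z)$, which are finite sums of vertex operators and their derivatives. As $q\to1$ they tend to the coordinates $c_1(z),\dots,c_L(z)$ in (\ref{slice}), expressed by a difference Miura transform (Theorem \ref{exist}). The ordered regularized products of these fields form a basis of $\WW_\beta$ (Theorem \ref{pbw}), and the $T_k(z)$ satisfy a closed system of exchange relations (Corollary \ref{rel}). For $E_8$ alone this gives an algebra for each of the thirty elliptic classes.

The method is of independent interest. Bershtein, Bourgine and Fursman \cite{BBF}, developing a proposal of Bershtein, describe free field realizations by \emph{chiral cluster seeds}, in which cluster variables are replaced by vertex operators. They verify a Laurent property in examples with finitely many seeds, and leave the case of infinitely many seeds as a problem. Working with a version of these seeds without loops and two--cycles, we prove that a mutation identifies the joint kernels of the screening operators of two seeds (Theorem \ref{mut}). The Laurent phenomenon follows, with no finiteness assumption on the mutation class (Corollaries \ref{laurent} and \ref{qp}). The key observation is that a chiral mutation is a linear transformation of free fermions.

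Several ideas come from ordinary cluster theory. Theorem \ref{mut} is the analogue of the invariance of upper bounds \cite{BFZ}. Its proof uses the two decompositions of a mutation into a dilogarithm and a monomial map \cite{FG}, in the spirit of \cite{GHK}. The sequence of mutations in Section \ref{fields} is the one used in \cite{GLS,SW}; for its relation to $q$--characters see \cite{HeL}. Combinatorial rules for solving fermionic screening conditions were given in \cite{FJM1}.

We do not prove here that our algebras depend only on the braid represented by $\beta$, nor that their conformal limits are the corresponding ordinary W--algebras, and we do not realize them as Hecke algebras in the sense of \cite{Se1}.

The paper is organized as follows. Section \ref{gen} sets up the screening condition and solves it for a single screening operator. Section \ref{seeds} treats mutations. Section \ref{class} contains the facts about the difference Miura transform that we need. In Section \ref{def} we define the deformed W--algebras, prove the main theorems and give examples.

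\numberwithin{equation}{subsection}

\section{Generalities on screening operators}\label{gen}

\subsection{Symbols of vertex operators}\label{symb}

In this section we introduce commutative symbols of normally ordered products. They will be turned into operators in Section \ref{fock}.

Let $\Gamma\subset\C$ be a finitely generated subgroup. Its group ring $R=\Z[\Gamma]$, with basis $[a]$, $a\in\Gamma$, is an integral domain. For $\nu=\sum n_a[a]$ we put $\bar\nu=\sum n_a[-a]$ and $|\nu|=\sum n_a$, and we write $\nu\geq0$ if all $n_a\geq0$. Fix an odd entire function $\vt$ with $\vt'(0)=1$ and without zeros in $\Gamma\setminus\{0\}$, and put
$$
\vt^\nu(w)=\prod_a\vt(w-a)^{n_a}.
$$
If $|\nu|=0$ then $\vt^\nu(-w)=\vt^{\bar\nu}(w)$. We shall use the \emph{rational} case $\vt(w)=w$ and the \emph{trigonometric} case $\vt(w)=2\sinh(w/2)$. In the latter $z=e^w$ is the usual argument of a vertex operator. The sign $\oint$ denotes the sum of the residues at the points of $\Gamma$.

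Let $\Lambda$ be a free $R$--module. The elements of a chosen basis are called \emph{letters}. A \emph{configuration} assigns to each letter $u$ and each $a\in\Gamma$ an invertible holomorphic germ $u(y)$ at $y=a$. A \emph{symbol} is a polynomial in the values $u(a)^{\pm1}$ and the derivatives $u^{(n)}(a)$, regarded as a function of the configuration. It is \emph{polynomial in $u$} if it contains no negative powers of the $u(a)$. We denote the algebra of symbols by $\PP$. It is spanned by the Taylor coefficients, at points of $\Gamma$, of the \emph{moving monomials} $\prod_su_s(y_s)^{\pm1}$.

For $\lambda=\sum n_{u,a}[a]u\in\Lambda$ we put $e^\lambda(y)=\prod u(y+a)^{n_{u,a}}$ and call $e^\lambda=e^\lambda(0)$ a \emph{monomial}. Automorphisms of the $R$--module $\Lambda$ act on $\PP$. The algebra $\PP$ is graded by $|\Lambda|=\Lambda\otimes_R\Z$, the degree of $e^\lambda$ being the image $|\lambda|$ of $\lambda$.

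For an $R$--linear map $\partial:\Lambda\to R$ we denote by $\sigma^\partial_w$ the substitution
$$
u(y)\mapsto u(y)\,\vt^{\partial u}(w-y),\qquad\mbox{so that}\qquad\sigma_w^\partial e^\lambda=\vt^{\partial\lambda}(w)\,e^\lambda .
$$
For a symbol $P$ the function $\sigma^\partial_wP$ is meromorphic in $w$ and has finitely many poles in $\Gamma$.

\subsection{The screening condition}\label{scr}

A \emph{vertex} is a triple $v=(h,\xi,\partial)$, where $h\in\Gamma\setminus\{0\}$, $\xi\in\Lambda$, $|\xi|\neq0$, and $\partial:\Lambda\to R$ is an $R$--linear map with
$$
\partial\xi=[h]-[-h].
$$
We write $X(w)=e^\xi(w)$. The \emph{opposite} vertex is $-v=(h,-\xi,-\partial)$.

\begin{definition}
A symbol $P$ is regular at $v$ if
\begin{equation}\label{reg}
\oint S(w)\,\sigma_w^\partial P\,dw=0
\end{equation}
for every configuration and every family $S$ of holomorphic germs at the points of $\Gamma$ such that $S(w+h)=-X(w)S(w-h)$.
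\end{definition}

Here $S$ stands for a screening current and $\vt^{\partial\lambda}$ for its contraction with $e^\lambda$. Condition (\ref{reg}) is the usual requirement that the commutator of $P$ with the screening current be a total difference. For example, if $\partial\lambda=-1$ then $e^\lambda(1+X(h)^{-1})$ is regular. The following properties are immediate.
\begin{itemize}
\item[(a)] A monomial $e^\lambda$ with $\partial\lambda\geq0$ is regular, and so is any symbol in letters annihilated by $\partial$.
\item[(b)] If a linear form $\phi$ on $|\Lambda|$ vanishes on $|\xi|$, then the $\phi$--homogeneous components of a regular symbol are regular. (Rescale the letters by constants.)
\item[(c)] If $\tau$ is an automorphism of $\Lambda$, then $\tau P$ is regular at $v$ if and only if $P$ is regular at $(h,\tau^{-1}\xi,\partial\tau)$.
\end{itemize}

\subsection{Free fermions}\label{ferm}

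In this section we describe all symbols regular at one vertex $v$. Let $\psi$ be a new letter and let $\FF$ be the algebra of symbols in $\psi$ with coefficients in $\PP$. The substitution $e^\lambda\mapsto e^\lambda\prod_a\psi(a)^{n_a}$, where $\partial\lambda=\sum n_a[a]$, defines an embedding $\PP\to\FF$, $P\mapsto P^\psi$. One recovers $P$ by setting $\psi=1$.

Let $\mathbb K$ be the $\PP$--module of families $f=(f_a)_{a\in\Gamma}$ with $f_a\in\PP((w-a))$, almost all of which have no pole. Let $\mathbb O\subset\mathbb K$ consist of the families without poles, and put $\mathbb D=\mathbb K/\mathbb O$ and $(f,g)=\oint fg\,dw$. The family equal to $(w-a)^{-n}$, $n\geq1$, at $a$ and to zero elsewhere is called \emph{standard}. The standard families give a basis of $\mathbb D$. For $f\in\mathbb K$ we define $\PP$--linear operators on $\FF$ by
$$
\psi^\pm[f]F=\oint f(w)\,\psi(w)^{\pm1}\,F\big|_{\psi(y)\mapsto\psi(y)\vt(w-y)^{\pm1}}\,dw .
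$$
The next lemma is a form of the boson--fermion correspondence.

\begin{lemma}\label{bf}
The operators $\psi^\pm[f]$ anticommute, except that
$$
\psi^+[f]\psi^-[g]+\psi^-[g]\psi^+[f]=(f,g).
$$
They annihilate $1$ if $f\in\mathbb O$. If $f_i$ and $g_j$ run through lifts of two ordered bases of $\mathbb D$, then the ordered products $\psi^+[f_{i_1}]\cdots\psi^+[f_{i_r}]\psi^-[g_{j_1}]\cdots\psi^-[g_{j_s}]1$ without repeated factors form a $\PP$--basis of $\FF$.
\end{lemma}

\begin{proof}
A product of these operators is an iterated residue whose integrand contains a factor $\vt(w-w')^{\pm1}$ for each pair of variables. Interchanging two operators changes the sign of the integrand, since $\vt$ is odd, and changes the order of two residues. The latter produces the residue at $w=w'$. It occurs only for the pair $\psi^+[f],\psi^-[g]$, and it equals $(f,g)$. The statement about $\mathbb O$ is clear.

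We obtain a map from the Fock module of a Clifford algebra to $\FF$. It comes by extension of scalars from the analogous map over $\C$, whose source is irreducible. So it remains to prove surjectivity. Let $m=\prod\psi(w_s)^{\varepsilon_s}$ and $\Delta=\prod_{s<t}\vt(w_s-w_t)^{\varepsilon_s\varepsilon_t}$. Expand at a point of $\Gamma^r$, first in $w_r$, then in $w_{r-1}$, and so on. All coefficients of the expansion of $\Delta m$ are in the image. Multiplying by the expansion of $\Delta^{-1}$ we see that so are all Taylor coefficients of $m$.
\end{proof}

We define mutually adjoint invertible operators on $\mathbb K$ by
$$
(Af)(w)=X(w-h)f(w-2h),\qquad(A^*g)(w)=X(w+h)g(w+2h).
$$

\begin{lemma}\label{ker}
A symbol $P$ is regular at $v$ if and only if $\psi^+[f]P^\psi=0$ for all $f\in\mathbb O$ with $(1+A)f=0$. In this case $P^\psi$ is a $\PP$--linear combination of elements
\begin{equation}\label{span}
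\psi^+[f_1]\cdots\psi^+[f_r]\,\psi^-[(1+A^*)g_1]\cdots\psi^-[(1+A^*)g_s]\,1
\end{equation}
with standard $f_i,g_j$. The symbol $P$ is regular at $-v$ if and only if $\psi^-[g]P^\psi=0$ for all $g\in\mathbb O$ with $(1+A^*)g=0$.
\end{lemma}

\begin{proof}
The substitution $P\mapsto P^\psi$ turns $X(w)$ into $X(w)\psi(w+h)/\psi(w-h)$. Put $S=f\psi$. Then the equation for $S$ becomes $(1+A)f=0$, and the left hand side of (\ref{reg}) becomes $\psi^+[f]P^\psi$. For $-v$ put $S=g/\psi$. This proves both criteria.

Choose representatives for $\Gamma/2h\Z$. The families $(1+A^*)g$ with $g$ standard, together with the standard families at the representatives, form a basis of $\mathbb D$. Use it for the $\psi^-$ in Lemma \ref{bf}. A solution $f\in\mathbb O$ of $(1+A)f=0$ is orthogonal to the basis elements of the first kind, and its germs at the representatives are arbitrary. Hence the operators $\psi^+[f]$ include the partial derivatives with respect to all basis elements of the second kind. So these elements do not occur in $P^\psi$.
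\end{proof}

\section{Mutations of chiral seeds}\label{seeds}

\subsection{Chiral dilogarithms}\label{dilog}

Let $v=(h,\xi,\partial)$ be a vertex. For an integer $n\neq0$ put
$$
\xi^{(n)}=\frac{[nh]-[-nh]}{[h]-[-h]}\,\xi,\qquad\partial^{(n)}=([-nh]-[nh])\,\partial,
$$
$$
D_nP=\frac1{\vt(2nh)}\oint e^{\xi^{(n)}}(w)\,\sigma_w^{\partial^{(n)}}P\,dw,\qquad
\Psi_\pm(v)=\exp\sum_{n\geq1}\frac{(-1)^{n-1}}n\,D_{\pm n}.
$$
The operator $D_n$ has degree $n|\xi|$. Thus $\Psi_\pm=\Psi_\pm(v)$ is an invertible operator on the completion of $\PP$ in the direction $\pm|\xi|$. Passing to $-v$ replaces $D_n$ by $-D_{-n}$, so $\Psi_\pm(-v)=\Psi_\mp(v)^{-1}$. We also define an automorphism $\tau$ of $\Lambda$ by
$$
\tau\lambda=\lambda+[h]\,\partial(\lambda)\,\xi,\qquad\tau^{-1}\lambda=\lambda-[-h]\,\partial(\lambda)\,\xi .
$$

\begin{proposition}\label{rank1}
If $P$ is regular at $v$, then the series $\Psi_\pm P$ are finite, they are regular at $-v$, and
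\begin{equation}\label{inv}
\Psi_+P=\tau\,\Psi_-P .
\end{equation}
The map $\Psi_-$ is a bijection from the symbols regular at $v$ onto the symbols regular at $-v$.
\end{proposition}

\begin{proof}
Under $P\mapsto P^\psi$ the operator $D_n$ corresponds to the $\PP$--linear operator
$$
F\mapsto\frac1{\vt(2nh)}\oint e^{\xi^{(n)}}(w)\,\frac{\psi(w+nh)}{\psi(w-nh)}\,F\Big|_{\psi(y)\mapsto\psi(y)\frac{\vt(w+nh-y)}{\vt(w-nh-y)}}\,dw
$$
on $\FF$, which annihilates $1$. Its products with $\psi^\pm[f]$ in the two orders are iterated residues of one and the same function of $(w,w')$. The commutator is therefore given by the residue at $w=w'\pm nh$, and we find
$$
[D_n,\psi^+[f]]=\psi^+[A^nf],\qquad[D_n,\psi^-[g]]=-\psi^-[(A^*)^ng].
$$
It follows that conjugation by $\Psi_\pm$ replaces $f$ by $(1+A^{\pm1})f$ in $\psi^+[f]$, and $g$ by $(1+(A^*)^{\pm1})^{-1}g$ in $\psi^-[g]$. Thus $\Psi_+$ and $\Psi_-$ send the element (\ref{span}) to
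$$
\prod_i\psi^+[(1+A)f_i]\prod_j\psi^-[g_j]\,1\quad\mbox{and}\quad\prod_i\psi^+[(1+A^{-1})f_i]\prod_j\psi^-[A^*g_j]\,1,
$$
respectively. These expressions are finite, and they are annihilated by $\psi^-[g]$ if $g\in\mathbb O$ and $(1+A^*)g=0$. By Lemma \ref{ker} this proves the first two assertions.

The map $\tau$ corresponds to the substitution $\psi(y)\mapsto X(y+h)\psi(y+2h)$. Conjugation by it sends $\psi^+[f]$ to $\psi^+[Af]$ and $\psi^-[g]$ to $\psi^-[(A^*)^{-1}g]$. This gives (\ref{inv}). The inverse of $\Psi_-(v)$ is $\Psi_+(-v)$.
\end{proof}

\begin{remark}
In a Fock space realization of the trigonometric case, $\vt(2nh)D_n$ is the commutator with the constant term of the vertex operator $e^{\xi^{(n)}}$. So $\Psi_\pm$ are conjugations by formal series of operators, and they respect operator products.
\end{remark}

\subsection{The Laurent phenomenon}

\begin{definition}
A chiral seed $\s$ is a finite or infinite family of vertices $v_k=(h_k,\xi_k,\partial_k)$ such that the $|\xi_k|$ are linearly independent and the elements $\langle k,l\rangle=([-h_k]-[h_k])\,\partial_k\xi_l$ satisfy
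\begin{equation}\label{herm}
\langle l,k\rangle=\overline{\langle k,l\rangle}.
\end{equation}
We denote by $\WW(\s)$ the space of symbols regular at all vertices of $\s$.
\end{definition}

Condition (\ref{herm}) says that the contraction $\vt^{\langle k,l\rangle}(w-y)$ of $X_k(w)$ with $X_l(y)$ is symmetric, that is, these vertex operators are mutually local.

A vertex $v_k$ is \emph{mutable} if for every $l\neq k$ either $\partial_l\xi_k\leq0$ or $\partial_l\xi_k\geq0$. Let $\tau$ be the automorphism attached to $v_k$. The mutated seed $\mu_k\s$ consists of $v'_k=-v_k$, of the vertices $v_l'=v_l$ with $\partial_l\xi_k\leq0$, and, for $\partial_l\xi_k\geq0$, of the vertices $v_l'$ with $h_l'=h_l$ and
\begin{equation}\label{rule}
\xi_l'=\tau^{-1}\xi_l=\xi_l-[-h_k]\,\partial_k(\xi_l)\,\xi_k,\qquad\partial_l'=\partial_l\tau=\partial_l+[h_k]\,\partial_l(\xi_k)\,\partial_k .
\end{equation}
If $\partial_l\xi_k=0$ then $\partial_k\xi_l=0$ and the two prescriptions agree.

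Let us check (\ref{herm}) for $\mu_k\s$. It is clear for two vertices treated alike. It is also clear for pairs containing $v_k'$, since $\tau^{-1}\xi_k=[-2h_k]\xi_k$ and $\partial_k\tau=[2h_k]\partial_k$. If $v_m$ is unchanged and $v_l$ is changed by (\ref{rule}), then
$$
\langle m,l\rangle'=\langle m,l\rangle-[-h_k]\langle m,k\rangle\,\partial_k\xi_l,\qquad\langle l,m\rangle'=\langle l,m\rangle+[h_k]\langle l,k\rangle\,\partial_k\xi_m,
$$
and these elements are conjugate by (\ref{herm}).

\begin{lemma}\label{comm}
Let $l\neq k$ and $\pm\partial_l\xi_k\geq0$. If $P$ is regular at $v_l$, then so are $\Psi_\pm(v_k)P$ and $\Psi_\pm(v_k)^{-1}P$, provided they are finite.
\end{lemma}

\begin{proof}
Let $\pm n>0$ and $\nu=\partial_l\xi_k^{(n)}$, so that $\nu\geq0$. Up to a constant, the left hand side of (\ref{reg}) for $v_l$ and $D_nP$ equals
$$
\oint dw\oint dw'\;S(w)\,\vt^\nu(w-w')\,e^{\xi_k^{(n)}}(w')\,\sigma_w^{\partial_l}\sigma_{w'}^{\partial_k^{(n)}}P .
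$$
The factor $\vt^\nu$ is entire. So the poles lie on lines $w={\rm const}$ and $w'={\rm const}$, and we may take the residues in $w$ first. Fix a generic $w'$. The substitution with index $w'$ produces a new configuration. By (\ref{herm}) it multiplies $X_l(w)$ by $\vt^\nu(w+h_l-w')/\vt^\nu(w-h_l-w')$. Hence $S(w)\vt^\nu(w-w')$ satisfies the difference equation for the new configuration, and the sum of residues in $w$ vanishes. Thus $D_n$ preserves regularity at $v_l$.

Now choose a linear form $\phi$ with $\phi(|\xi_k|)=1$ and $\phi(|\xi_l|)=0$. By property (b) of Section \ref{scr}, each $\phi$--homogeneous component of $\Psi_\pm^{\pm1}P$ is a finite sum of regular symbols.
\end{proof}

\begin{theorem}\label{mut}
If $v_k$ is mutable, then $\Psi_-(v_k)$ is a bijection of $\WW(\s)$ onto $\WW(\mu_k\s)$.
\end{theorem}

\begin{proof}
By Proposition \ref{rank1} it is enough to show the following: if $P$ is regular at $v_k$ and $l\neq k$, then $P$ is regular at $v_l$ if and only if $\Psi_-P$ is regular at $v_l'$. For $\partial_l\xi_k\leq0$ this is Lemma \ref{comm}. For $\partial_l\xi_k\geq0$ the same lemma shows that $P$ is regular at $v_l$ if and only if $\Psi_+P$ is. Now use (\ref{inv}) and property (c) of Section \ref{scr}.
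\end{proof}

\begin{corollary}\label{laurent}
Let $\s'$ be obtained from $\s$ by any sequence of mutations at mutable vertices, and let $\partial'_k\lambda\geq0$ for all vertices of $\s'$. Then the inverse mutations transform $e^\lambda$ into a finite symbol, which belongs to $\WW(\s)$.
\end{corollary}

These symbols are the chiral cluster monomials. To see that Corollary \ref{laurent} applies to arbitrary sequences for a large class of seeds, consider a finite quiver without loops and two--cycles whose arrows $\alpha$ have degrees $\deg\alpha\in\Gamma$. Take letters $\xi_k,Q_k$ for each of its vertices, and put $h_k=h$, $\partial_kQ_l=\delta_{kl}$, $\partial_k\xi_k=[h]-[-h]$ and
\begin{equation}\label{quiver}
\partial_k\xi_l=\sum_{\alpha:k\to l}[\deg\alpha-h]-\sum_{\alpha:l\to k}[h-\deg\alpha],\qquad k\neq l .
\end{equation}

\begin{corollary}\label{qp}
If the quiver carries a nondegenerate potential, in the sense of \cite{DWZ}, which is homogeneous of degree $2h$, then all vertices remain mutable after every sequence of mutations. In particular this holds for every acyclic quiver, with arbitrary degrees.
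\end{corollary}

\begin{proof}
By (\ref{rule}), mutation at $k$ adds an arrow of degree $\deg\alpha+\deg\alpha'$ for each path $\alpha\alpha'$ through $k$. It reverses the arrows ending and starting at $k$, and gives them the degrees $-\deg\alpha$ and $2h-\deg\alpha'$, respectively. Two--cycles of degree $2h$ cancel in (\ref{quiver}). This is the mutation of graded quivers with potential of \cite{AO}, where it is shown that the reduction of \cite{DWZ} can be performed homogeneously and so removes only two--cycles of degree $2h$. Nondegeneracy means that no two--cycles ever remain. The zero potential on an acyclic quiver is nondegenerate \cite{DWZ}.
\end{proof}

\subsection{Comparison with ordinary cluster variables}

The \emph{Newton polytope} of a symbol is the convex hull of the degrees of its nonzero homogeneous components.

\begin{lemma}\label{newton}
Let $P$ be obtained from a monomial by finitely many maps $\Psi_-(v)^{-1}$, each applied to a symbol regular at $-v$. Then the components of $P$ at the extreme points of its Newton polytope are monomials.
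\end{lemma}

\begin{proof}
By induction we may assume that $P$ is regular at $v$ and that $P'=\Psi_-(v)P$ has the required property. Then $\Psi_+(v)P=\tau P'$ has it too. Let $\phi$ be a generic real linear form on $|\Lambda|$. The component of $P$ on which $\phi$ is maximal coincides with that of $\Psi_-P$ if $\phi(|\xi|)>0$, and with that of $\Psi_+P$ if $\phi(|\xi|)<0$.
\end{proof}

Let $\ev:\PP\to\C[|\Lambda|]$ be the restriction to configurations in which each letter is one and the same constant at all points. It preserves degrees and does not annihilate monomials.

\begin{lemma}\label{const}
In the rational case $\ev\circ\,\Psi_-^{\pm1}$ is the composition of $\ev$ with the substitution $e^{|\lambda|}\mapsto e^{|\lambda|}(1+X^{-1})^{\pm|\partial\lambda|}$.
\end{lemma}

\begin{proof}
Let $P$ have degree $|\lambda|$. As $w\to\infty$, the substitution in the definition of $D_n$ multiplies $u(y)$ by $1+2nh|\partial u|/w+O(w^{-2})$, and the derivatives of this factor in $y$ are $O(w^{-2})$. At a constant configuration the integrand is a rational function with all its poles in $\Gamma$. Taking the residue at infinity we get $\ev D_nP=|\partial\lambda|X^n\ev P$. Finally $|\partial\xi|=0$.
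\end{proof}

\section{Difference Drinfeld--Sokolov reduction for positive braids}\label{class}

\subsection{The Miura transform}

Let $(a_{ij})$ be the Cartan matrix of $\g$, and let $d_i$ be positive integers such that $(d_ia_{ij})$ is symmetric. Let $N\subset G$ be the upper unipotent subgroup and $\varphi_i:SL_2\to G$ the root homomorphisms. We put
$$
x_i(c)=\varphi_i\begin{pmatrix}1&c\\0&1\end{pmatrix},\quad
B_i(c)=x_i(c)\dot s_i=\varphi_i\begin{pmatrix}c&-1\\1&0\end{pmatrix},\quad
M_i(Y)=\varphi_i\begin{pmatrix}Y&0\\1&Y^{-1}\end{pmatrix}.
$$
From now on $\beta=(j_1,\dots,j_L)$ is a Garside word. This means that braid moves transform some power of $\beta$ into a word containing a reduced word of $w_0$ as a consecutive subword. In particular every simple root occurs in $\beta$. We extend $\beta$ to $\Z$ by $j_{k+L}=j_k$ and call $j_k$ the \emph{colour} of $k$. We denote by $k^+$ and $k^-$ the next and the previous index of the same colour.

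For $n\in N$ and $Y\in\C^\times$ there are unique $c\in\C$ and $n'\in N$ with $nB_i(c)=M_i(Y)n'$. Indeed, $n$ is the product of some $x_i(b)$ and an element of the unipotent radical of the $i$-th minimal parabolic subgroup. This radical is normalized by $\varphi_i(SL_2)$, and the condition becomes $b+c=Y$. So, given $Y_k\in\C^\times$, the equations
\begin{equation}\label{rec}
n_{k-1}B_{j_k}(c_k)=M_{j_k}(Y_k)\,n_k
\end{equation}
can be solved from left to right. We denote by $c_k^{[a]}$, $k\geq a$, the solution with $n_{a-1}=1$. It is a Laurent polynomial in the $Y_l$.

\begin{lemma}\label{stab}
There is an integer $d$ such that in any solution of (\ref{rec}) the values $n_{k-1}$ and $c_k$ are determined by $Y_{k-d},\dots,Y_k$. In particular $c_k^{[a]}$ is equal to a fixed Laurent polynomial $c_k$ for all $a\leq k-d$.
\end{lemma}

\begin{proof}
For a word $\mathbf j$, parameters $c$ and $n\in N$, solve the equations $nB_j(c)=B_j(\tilde c)\tilde n$ letter by letter, and let $\pi_{\mathbf j}(n,c)\in N$ be the last $\tilde n$. Suppose that $\mathbf j$ is a reduced word of $w$. Then $c\mapsto B_{\mathbf j}(c)$, the product of the $B_j(c_j)$, is a bijection onto $N_w\dot w$, where $N_w=N\cap\dot wN^-\dot w^{-1}$, and $N\dot wN=N_w\dot w\times N$. So $\pi_{\mathbf j}$ depends only on $n$ and $B_{\mathbf j}(c)$, and it equals $1$ if $w=w_0$. Consequently the property $\pi_{\mathbf j}\equiv1$ is invariant under braid moves. It also passes to any word containing $\mathbf j$. Hence it holds for all sufficiently long segments of our periodic word.

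For two solutions $(n_k,c_k)$ and $(\tilde n_k,\tilde c_k)$ with the same $Y_k$ we have
$$
(\tilde n_{k-1}^{-1}n_{k-1})\,B_{j_k}(c_k)=B_{j_k}(\tilde c_k)\,(\tilde n_k^{-1}n_k).
$$
So they coincide after such a segment.
\end{proof}

Thus (\ref{rec}) has a unique solution on all of $\Z$. Let the $Y_k$ be functions of $z\in\C^\times$ with $Y_{k+L}(z)=Y_k(pz)$. By uniqueness $n_L(z)=n_0(pz)$, and therefore
\begin{equation}\label{miura}
B_{j_1}(c_1(z))\cdots B_{j_L}(c_L(z))=n_0(z)^{-1}\,M_{j_1}(Y_1(z))\cdots M_{j_L}(Y_L(z))\,n_0(pz).
\end{equation}
This gauge transformation brings a triangular $p$--difference connection to the form (\ref{slice}). We call $(Y_k)\mapsto(c_k)$ the \emph{Miura transform} of $\beta$.

\subsection{Adding a letter}

We now express $c^{[a]}_m$ through $c_m^{[a+1]}$. Put
$$
X_k=Y_kY_{k^+}\prod_{k<l<k^+}Y_l^{a_{j_lj_k}},
$$
and let $a=k_0<k_1<\cdots$ be the indices of colour $j=j_a$ starting from $a$.

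\begin{lemma}\label{add}
For $m>a$ the function $c_m^{[a]}$ is obtained from $c_m^{[a+1]}$ by the substitution
$$
Y_{k_{r+1}}\mapsto Y_{k_{r+1}}(1+\zeta_r^{-1}),\qquad\zeta_0=X_{k_0},\quad\zeta_r=X_{k_r}(1+\zeta_{r-1}),
$$
which does not change the variables of other colours.
\end{lemma}

\begin{proof}
We have $n_a=x_j(b_a)$ with $b_a=-1/Y_a$. Define $Y'_l$ and $b_l$ for $l>a$ by
$$
x_j(b_{l-1})M_{j_l}(Y_l')=M_{j_l}(Y_l)\,x_j(b_l).
$$
If $(n_l',c_l)$ solves (\ref{rec}) for $Y'$ with $n'_a=1$, then $(x_j(b_l)n_l',c_l)$ solves it for $Y$. Hence $c_m^{[a]}(Y)=c_m^{[a+1]}(Y')$. For $j_l\neq j$ we find $Y_l'=Y_l$ and $b_l=b_{l-1}Y_l^{-a_{j_lj}}$. For $j_l=j$ we find $Y_l'=Y_l-b_{l-1}$ and $b_l=b_{l-1}/(Y_lY_l')$. By induction on $r$, $-b_{l-1}=Y_l/\zeta_r$ for $l=k_{r+1}$.
\end{proof}

\section{Deformations of W--algebras}\label{def}

\subsection{The seed of a word}\label{word}

In Sections \ref{word} and \ref{fields} we work in the rational case with $\Gamma=\Z h$, $h\neq0$. Let $\Lambda$ have the letters $Y_k$, $k\in\Z$, and let $Y_k^*:\Lambda\to R$ be the coordinate maps. Put $h_k=d_{j_k}h$ and $\{n\}_k=([nh_k]-[-nh_k])/([h_k]-[-h_k])\in R$. We define vertices $v_k=(h_k,\xi_k,\partial_k)$ by
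\begin{equation}\label{xi}
\xi_k=[h_k]Y_k+[-h_k]Y_{k^+}+\sum_{k<l<k^+}\{a_{j_lj_k}\}_l\,Y_l,\qquad\partial_k=Y_k^*-Y_{k^+}^* .
\end{equation}
Apart from $\partial_k\xi_k=[h_k]-[-h_k]$, the only elements $\partial_l\xi_k$ that can be nonzero are
$$
\partial_{k^+}\xi_k=[-h_k],\qquad\partial_k\xi_{k^+}=-[h_k],
$$
$$
\partial_l\xi_k=\{a_{j_lj_k}\}_l,\qquad\partial_k\xi_l=-\{a_{j_kj_l}\}_k\qquad(k<l<k^+<l^+).
$$
Condition (\ref{herm}) follows from the symmetry of $(d_ia_{ij})$. The first letter in $\xi_k$ is $Y_k$, the last one is $Y_{k^+}$, and both coefficients are units. Hence for any $m$ the elements
\begin{equation}\label{basis}
\xi_k\quad(k\in\Z),\qquad Y_l\quad(l^-<m\leq l)
\end{equation}
form a basis of $\Lambda$. In particular the $v_k$ form a seed. We denote the corresponding space of regular symbols by $\WW^0$.

We order $|\Lambda|$ lexicographically, giving priority to the letters with larger index. Then $|\xi_k|>0$. The \emph{leading component} of a symbol is its nonzero homogeneous component of maximal degree.

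\begin{proposition}\label{dom}
The leading component of any nonzero $P\in\WW^0$ is polynomial in all the $Y_k$.
\end{proposition}

\begin{proof}
Let $P_m$ be the leading part of $P$ with respect to the degrees in the letters $Y_l$, $l\geq m$, only. By property (b) of Section \ref{scr} it is regular at $v_k$ if $k^+<m$. We prove by descending induction on $k$ that $P_{k^+}$ is polynomial in $Y_k$. This is trivial for large $k$.

The symbol $P'=P_{k^++1}$ is regular at $v_k$. It is a sum of homogeneous components of $P_{k^{++}}$, so it is polynomial in $Y_{k^+}$. Since $X_k$ is polynomial in $Y_{k^+}$, so is $\Psi_+(v_k)P'$. By (\ref{xi}), the coefficient of $Y_k$ in $\tau^{-1}Y_l$ equals $1$ for $l=k^+$ and $0$ for all other $l$. Therefore $\Psi_-(v_k)P'=\tau^{-1}\Psi_+(v_k)P'$ is polynomial in $Y_k$. Its part of maximal degree in $Y_{k^+}$ is the same as that of $P'$, which is $P_{k^+}$.
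\end{proof}

\subsection{Construction of the generating fields}\label{fields}

We say that a symbol has \emph{highest term} $Y_m$ if it equals $Y_m(0)(1+F)$, where $F$ is a linear combination of Taylor coefficients of products $X_{l_1}(y_1)^{-1}\cdots X_{l_r}(y_r)^{-1}$ with $r\geq1$ and all $l_s<m$.

\begin{proposition}\label{rat}
For every $m$ there is $T^0_m\in\WW^0$ with highest term $Y_m$ such that $\ev T_m^0=c_m$.
\end{proposition}

\begin{proof}
Let $\s_a$ be the seed formed by the $v_k$ with $k\geq a$. By descending induction on $a\leq m$ we construct $T^{[a]}\in\WW(\s_a)$ with highest term $Y_m$, involving only $Y_a,\dots,Y_m$, and such that $\ev T^{[a]}=c_m^{[a]}$. We start with $T^{[m]}=Y_m(0)$.

Let $a<m$, let $k_0<k_1<\cdots$ be as in Lemma \ref{add}, and put
$$
u_r=(h_a,\eta_r,\varepsilon_r),\qquad\eta_r=\xi_{k_0}+\dots+\xi_{k_r},\qquad\varepsilon_r=\partial_{k_0}+\dots+\partial_{k_r}=Y_a^*-Y_{k_{r+1}}^* .
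$$
We claim that one can mutate $\s_a$ successively at $u_0=v_a,u_1,u_2,\dots$, that the vertices of other colours never change, and that just before the mutation at $u_r$, $r\geq1$, the vertices of colour $j_a$ are
$$
v_{k_1},\dots,v_{k_{r-1}},\ -u_{r-1},\ u_r,\ v_{k_{r+1}},\ v_{k_{r+2}},\dots
$$
Indeed, for $l>a$ of another colour $\partial_l\eta_r$ is $0$ or $\{a_{j_lj_a}\}_l\leq0$. For the vertices of colour $j_a$ other than $u_r$, the only nonzero values on $\eta_r$ are
$$
-\varepsilon_{r-1}(\eta_r)=\partial_{k_{r+1}}(\eta_r)=[-h_a].
$$
So $u_r$ is mutable. Since $\varepsilon_r(-\eta_{r-1})=\varepsilon_r(\xi_{k_{r+1}})=-[h_a]$, rule (\ref{rule}) turns $-u_{r-1}$ into $v_{k_r}$ and $v_{k_{r+1}}$ into $u_{r+1}$. For $r=0$ only the second change occurs. This proves the claim.

Let $n$ be minimal with $k_n>m$. After $n$ mutations the seed consists of vertices of $\s_{a+1}$ and of $-u_{n-1}$ and $u_n$. The maps $\varepsilon_{n-1}$ and $\varepsilon_n$ annihilate all letters in $T^{[a+1]}$. So $T^{[a+1]}$ is regular at all vertices of this seed, and by Theorem \ref{mut}
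\begin{equation}\label{step}
T^{[a]}=\Psi_-(u_0)^{-1}\cdots\Psi_-(u_{n-1})^{-1}\,T^{[a+1]}
\end{equation}
belongs to $\WW(\s_a)$. The last factor acts trivially, and the others involve only $Y_a,\dots,Y_m$. It is clear that $T^{[a]}$ has highest term $Y_m$.

Put $Z_r=X_{k_0}\cdots X_{k_r}$. By Lemma \ref{const}, the $r$-th factor in (\ref{step}) corresponds under $\ev$ to the substitution $\rho_r$ which multiplies $Y_{k_{r+1}}$ by $1+Z_r^{-1}$ and divides $Y_a$ by the same expression. We have $\rho_{r-1}(Z_r)=X_{k_r}(1+Z_{r-1})$, and $\rho_s$ fixes $X_{k_r}$ for $s\leq r-2$. Hence $\rho_0\cdots\rho_{r-1}(Z_r)=\zeta_r$. So the composition of the $\rho_r$ acts on $\ev T^{[a+1]}$ by the substitution of Lemma \ref{add}, and $\ev T^{[a]}=c_m^{[a]}$. The induction is complete.

It remains to show that the process stops. By (\ref{step}), all components of $T^{[a]}-T^{[a+1]}$ have negative degree in $Y_a$. If this difference is nonzero, then some extreme point of the Newton polytope of $T^{[a]}$ has negative degree in $Y_a$. By Lemma \ref{newton} the corresponding component is a monomial, so $c_m^{[a]}$ depends on $Y_a$. By Lemma \ref{stab} this is impossible for $a<m-d$. Thus $T^{[a]}$ is independent of $a$ for $a\leq m-d$. This symbol is regular at all the $v_k$.
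\end{proof}

\subsection{Definition of deformed W--algebras}\label{defw}

Let $q=e^h$ and $p=e^\eta$ be multiplicatively independent complex numbers. From now on $\vt(w)=2\sinh(w/2)$ and $\Gamma=\Z h+\Z\eta$. We make the lattice $\Lambda$ of Section \ref{word} a free $\Z[\Gamma]$--module with letters $Y_1,\dots,Y_L$ by setting $Y_{k+L}=[\eta]Y_k$. In other words
$$
Y_{k+L}(w)=Y_k(w+\eta).
$$
The algebra of symbols remains the same, and $\xi_{k+L}=[\eta]\xi_k$. We define $\Z[\Gamma]$--linear maps and signs by
$$
\partial_k^\beta=\sum_{m\in\Z}[m\eta]\,\partial_{k+mL},\qquad\epsilon_k=\begin{cases}1&\mbox{if }k^+=k+L,\\-1&\mbox{otherwise.}\end{cases}
$$

\begin{definition}\label{main}
The space of fields $\WW_\beta$ of the deformed W--algebra associated to $\g$ and $\beta$ consists of the symbols $P$ such that
$$
\oint S(w)\,\sigma_w^{\partial^\beta_k}P\,dw=0,\qquad k=1,\dots,L,
$$
for all configurations and all families of germs with $S(w+h_k)=\epsilon_kX_k(w)S(w-h_k)$.
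\end{definition}

The space $\WW_\beta$ is invariant under translations by $\Gamma$. The contraction of $X_k$ with a monomial is defined by
\begin{equation}\label{kappa}
\kappa\big(X_k(w),e^\lambda(y)\big)=\frac{\vt^{\partial_k^\beta\lambda}(w-y+h_k)}{\vt^{\partial_k^\beta\lambda}(w-y-h_k)} .
\end{equation}
Summing (\ref{herm}) over the periods we see that $\kappa(X_k(w),X_l(y))=\kappa(X_l(y),X_k(w))$.

We compare $\WW_\beta$ with $\WW^0$ by changing the normal ordering.

\begin{proposition}\label{twist}
There is an invertible operator $\Theta$ on $\PP$ with $\Theta(\WW^0)=\WW_\beta$ which acts on each moving monomial as multiplication by an invertible holomorphic function of its positions. If $p$ is fixed, the positions are near $0$ and $h\to0$, this function is holomorphic in $h$ and tends to $1$.
\end{proposition}

\begin{proof}
The germs of $S$ on different cosets of $\Z h$ are independent. Translating by multiples of $\eta$, we may rewrite Definition \ref{main} as a condition for every $k\in\Z$ in which only the residues at the points of $\Z h$ occur. Write $w^\nu=\prod(w-a)^{n_a}$ for $\nu=\sum n_a[a]$, and put
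$$
E_k\big(w,e^\lambda(y)\big)=\vt^{\partial_k^\beta\lambda}(w-y)\big/(w-y)^{\partial_k\lambda}.
$$
This function is multiplicative in $\lambda$, and it is holomorphic and invertible near $w,y\in\Z h$. The integrand of the $k$-th condition for $\WW_\beta$ differs from that for $\WW^0$ by the factor $E_k$.

Use the basis (\ref{basis}), say with $m=1$, as the set of letters. For two such letters define
$$
e\big(X_k(w),u(y)\big)=e\big(u(y),X_k(w)\big)=E_k(w+h_k,u(y))\big/E_k(w-h_k,u(y)),
$$
and put $e=1$ if neither letter is an $X_k$. The definition is consistent when both letters are $X$'s, since $e$ is then the ratio of the symmetric function (\ref{kappa}) and its rational analogue. Extend $e$ bimultiplicatively. Put $\gamma(X_k)=-\epsilon_k/E_k(-h_k,X_k(0))$, and $\gamma=1$ for the remaining letters. For a moving monomial $M=\prod u_s(y_s)^{\varepsilon_s}$ let
$$
\theta(M)=\prod_s\gamma(u_s)^{\varepsilon_s}\prod_{s<t}e\big(u_s(y_s),u_t(y_t)\big)^{\varepsilon_s\varepsilon_t}\prod_{\varepsilon_s=-1}e\big(u_s(y_s),u_s(y_s)\big).
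$$
The factors of the last product are constants. The function $\theta$ is compatible with the cancellation $u(y)u(y)^{-1}=1$, and $\theta(MM')=\theta(M)\theta(M')e(M,M')$.

There is a unique linear operator $\Theta$ which acts on Taylor coefficients according to $M\mapsto\theta(M)M$. Indeed, a moving monomial is the exponential of a linear form in the Taylor coefficients of the $\log u$, and $\theta$ is a Gaussian function of this form. So on $e^\lambda$ times polynomials in the derivatives of the $\log u$, the operator $\Theta$ is a nonzero scalar times the exponential of a constant coefficient differential operator of order at most two without constant term. In particular it is invertible.

Now fix $k$ and consider expressions linear in $S$ and its derivatives, with coefficients in $\PP$. Define an invertible operator on them by
$$
\tilde\Theta\big(S(w)M\big)=E_k(w,M)\,\theta(M)\,S(w)M .
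$$
It takes the sum of residues (\ref{reg}) for $P$ to the sum of residues of Definition \ref{main} for $\Theta P$. Such an expression vanishes on all solutions of the difference equation for $S$ exactly when it is a linear combination of Taylor coefficients of the equation multiplied by moving monomials. By the choice of $e$ and $\gamma$, the operator $\tilde\Theta$ takes $\big(S(w+h_k)+X_k(w)S(w-h_k)\big)M$ to
$$
E_k(w+h_k,M)\,\theta(M)\,\big(S(w+h_k)-\epsilon_kX_k(w)S(w-h_k)\big)M .
$$
Hence $\Theta(\WW^0)=\WW_\beta$.

Finally, $E_k$ is holomorphic and invertible near $w=y=h=0$, so $e\to1$. The number $E_k(-h_k,X_k(0))$ equals $\vt(2h_k)/2h_k$, multiplied by $\vt(-\eta)/\vt(\eta-2h_k)$ if $k^+=k+L$. So it tends to $-\epsilon_k$, and $\gamma\to1$.
\end{proof}

The operators $\Theta^{\pm1}$ preserve degrees and the space of symbols polynomial in all the $Y_k$. Hence Proposition \ref{dom} holds for $\WW_\beta$ as well.

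For a symbol $P$ we denote by $P(w)$ its value on the translated configuration $Y_k(w+\cdot)$. We write $P(z)$ for the same function of $z=e^w$.

\begin{theorem}\label{exist}
Let $\g$ be a simple Lie algebra and $\beta$ a Garside word. For every $m\in\Z$ there is a unique $T_m\in\WW_\beta$ with highest term $Y_m$, and $T_{m+L}(z)=T_m(pz)$. Let $p$ be fixed and let $Y_1,\dots,Y_L$ be holomorphic functions on $\C^\times$ without zeros. Then, as $h\to0$, the value of $T_m(z)$ tends to the coordinate $c_m(z)$ of the Miura transform (\ref{miura}).
\end{theorem}

\begin{proof}
The operator $\Theta$ multiplies $Y_m(0)$ by a constant $\theta_m$. We put $T_m=\theta_m^{-1}\Theta T_m^0$.

The components of a difference of two symbols with highest term $Y_m$ have degrees $|Y_m|-\sum_{l<m}n_l|\xi_l|$ with $n_l\geq0$ not all zero. The coordinate of such a degree at the least $l$ with $n_l>0$ is negative. By Proposition \ref{dom} the difference vanishes if it lies in $\WW_\beta$. This proves uniqueness, and hence periodicity.

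The rational theory is invariant under simultaneous rescaling of $h$ and of all positions. So $T_m^0$ is a linear combination, with coefficients independent of $h$, of Taylor coefficients of moving monomials at points of $\Z h$, those of total order $n$ being multiplied by $h^n$. By Proposition \ref{twist} the limit of $T_m(z)$ is therefore $\ev T_m^0=c_m$, evaluated at the numbers $Y_k(z)$.
\end{proof}

\subsection{The Poincar\'e--Birkhoff--Witt theorem}

We define the \emph{normalized product}
\begin{equation}\label{prod}
T_{k_1}(w_1)\circ\cdots\circ T_{k_r}(w_r)
\end{equation}
as follows. Each factor is a combination of Taylor coefficients of moving monomials $Y_{k_s}(w_s)\prod X_l(y)^{-1}$. Multiply these monomials. For each pair consisting of an $X_l(y)^{-1}$ and a letter $u=Y_{k}$ or $u=X_{l'}^{-1}$ from a different factor, insert the contraction $\kappa(X_l(y),u)^{-1}$. Then take the Taylor coefficients. This is the operator product with the contractions of the highest terms removed. It is meromorphic in the $w_s$, and its leading component is $\prod Y_{k_s}(w_s)$.

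By a \emph{coefficient} of (\ref{prod}) we mean a coefficient of its iterated Laurent expansion at a point $(a_1,\dots,a_r)\in\Gamma^r$, taken first in $w_r$, then in $w_{r-1}$, and so on. Consider finite lexicographically nondecreasing sequences of triples $(k_s,a_s,n_s)\in\Z\times\Z h\times\Z_{\geq0}$. The coefficient of $\prod(w_s-a_s)^{n_s}$ in (\ref{prod}) is called the \emph{standard product} attached to such a sequence. The empty sequence gives $1$.

\begin{theorem}\label{pbw}
All coefficients of the products (\ref{prod}) belong to $\WW_\beta$. The standard products form a basis of $\WW_\beta$.
\end{theorem}

\begin{proof}
Let the $w_s$ be generic and close to the $a_s$, and apply the $k$-th screening condition to (\ref{prod}), integrating over small fixed circles around points of $\Gamma$. The poles inside these circles fall into $r$ groups, one for each factor. Consider the $s$-th group, and replace the other factors by moving monomials with product $M$. The contractions with $M$ multiply $Y_{k_s}$ and the $X_l$ by invertible functions. By (\ref{basis}) this is a change of configuration. The substitution in Definition \ref{main} multiplies $M$ by a function $f(w)$, and by (\ref{kappa}) the product $S(w)f(w)$ satisfies the difference equation for the new configuration. So the sum of the residues in the $s$-th group vanishes, because $T_{k_s}\in\WW_\beta$. It still vanishes after differentiation in the positions in $M$. Thus the contour integral vanishes identically in the $w_s$, and the first assertion follows on taking coefficients.

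The leading component of a standard product is $\prod Y_{k_s}^{(n_s)}(a_s)/n_s!$. These products form a basis of the space of symbols polynomial in all the $Y_k$. Hence the standard products are linearly independent. Moreover, by Proposition \ref{dom}, one can lower the leading degree of any nonzero $P\in\WW_\beta$ by subtracting a combination of standard products.

We show that this process terminates. Suppose that $P$ involves only letters $Y_l$ with $l\geq a$. Consider the degrees of the form
\begin{equation}\label{deg}
\mathbf n-\sum_{l<a}n_l|\xi_l|,\qquad n_l\geq0,\quad\mathbf n\mbox{ supported in }[a,\infty).
\end{equation}
If all coordinates of (\ref{deg}) are nonnegative, then all $n_l$ vanish, as in the proof of Theorem \ref{exist}. If the leading degree of a standard product is supported in $[a,\infty)$, then all its components have degrees of the form (\ref{deg}). By induction, all leading degrees met in the process are nonnegative and supported in $[a,\infty)$. Such degrees form a well ordered set.
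\end{proof}

\subsection{Realization in Fock spaces}\label{fock}

In this section $q$ and $p$ are algebraically independent. For $\nu=\sum n_a[a]$ put $\nu_n=\sum n_ae^{na}$. Write $\xi_k=\sum_{l=1}^LC_{lk}Y_l$ for $1\leq k\leq L$. At $p=0$ the matrix $C_1$ is triangular with diagonal entries $q^{d_{j_k}}$. Hence all matrices $C_n$, $n\neq0$, are invertible. We introduce oscillators $y_k[n]$ and $x_k[n]=\sum_l(C_{lk})_{-n}\,y_l[n]$, $n\neq0$, whose only nonzero commutators are determined by
$$
[x_k[n],y_l[-n]]=\frac{q^{nd_{j_k}}-q^{-nd_{j_k}}}n\,(\partial_k^\beta Y_l)_n .
$$
This bracket is skew--symmetric by (\ref{herm}).

For the zero modes take the lattice with basis $\mathsf y_k,\mathsf x_k$, $k\in\Z/L\Z$, and map it to $\Lambda\otimes_{\Z[\Gamma]}\Z$ by $\mathsf y_k\mapsto Y_k$, $\mathsf x_k\mapsto\xi_k$. It carries the skew form with $\omega(\mathsf y_k,\mathsf y_l)=0$ and $\omega(\mathsf x_k,\mu)=d_{j_k}|\partial_k^\beta\mu|$. Let $t^\mu t^{\mu'}=q^{\omega(\mu,\mu')}t^{\mu+\mu'}$ be the corresponding quantum torus. We represent $\prod_sY_{k_s}(z_s)\prod_rX_{l_r}(z'_r)^{-1}$ by the operator
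$$
t^{\sum\mathsf y_{k_s}-\sum\mathsf x_{l_r}}:\!\exp\sum_{n\neq0}\Big(\sum_sy_{k_s}[n]z_s^{-n}-\sum_rx_{l_r}[n](z_r')^{-n}\Big)\!:
$$
on the tensor product of a module over the torus and the Fock space of the oscillators. Here $y_{k+L}[n]=p^{-n}y_k[n]$, and similarly for $x_k[n]$. In this way the $T_k(z)$ and the standard products become formal series of operators.

Call $t^\mu$ a \emph{Cartan element} if $\mu$ maps to zero in $\Lambda\otimes_{\Z[\Gamma]}\Z$. It commutes with the oscillators and with the $t^{\mathsf x_k}$, and it commutes with each $T_k(z)$ up to a power of $q$. The deformed W--algebra $W_{q,p}(\g,\beta)$ is the algebra generated by the Fourier coefficients of the standard products and by the Cartan elements.

\begin{corollary}\label{rel}
Let $f_{kl}(x)=\exp\big(-\sum_{n>0}[y_k[n],y_l[-n]]\,x^n\big)$. Then
$$
f_{kl}(z'/z)\,T_k(z)T_l(z')-f_{lk}(z/z')\,T_l(z')T_k(z)
$$
is a finite sum of derivatives of delta functions supported at $z/z'\in q^\Z p^\Z$. Their coefficients are linear combinations of standard products multiplied by Cartan elements.
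\end{corollary}

\begin{proof}
By Wick's theorem the contraction of $X_k$ with $Y_l$ or $X_l$, in either order, is the expansion of (\ref{kappa}). So the two terms are the two expansions of the normally ordered form of $T_k(z)\circ T_l(z')$, whose matrix elements are rational functions. Their difference is given by the polar coefficients, and Theorem \ref{pbw} expands these in standard products. The leading degree of each standard product which occurs is obtained from that of $T_k\circ T_l$ by subtracting a combination of the $|\xi_m|$. Since the $|\xi_m|$ are linearly independent, the zero modes on the two sides differ, in all terms of this standard product, by one and the same Cartan element.
\end{proof}

\subsection{Examples}

Let $\beta$ be a Coxeter word and $p=t^2$. Rescale the arguments of the $Y_k$ by suitable powers of $t$. Then (\ref{xi}) becomes the expression of the root--type fields $A_i$ of \cite{FR} through their fields $Y_i$, the oscillators become those of $W_{q,t}(\g)$, and Definition \ref{main} is the condition imposed by the screening currents $S_i^+$, up to the normalization of zero modes.

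For $\g=\mathfrak{sl}_2$ and the word of length $L$ one has
$$
T_k(z)=Y_k(z)+Y_{k-1}(q^2z)^{-1}.
$$
For $L=1$ this is the current of the deformed Virasoro algebra \cite{SKAO}.

For $\g=\mathfrak{sl}_3$ and $\beta=(1,2,1)$ we have $Y_{k+3}(z)=Y_k(pz)$, and a direct check of the three screening conditions gives
\begin{align*}
T_1(z)&=Y_1(z)+\frac1{Y_0(q^2z)},\\
T_2(z)&=Y_2(z)+\frac{Y_0(qz)Y_1(qz)}{Y_{-1}(q^2z)}+\frac{q(p-1)}{p-q^2}\,\frac{Y_1(qz)}{Y_{-2}(q^3z)}+\frac1{Y_0(q^3z)Y_{-2}(q^3z)},\\
T_3(z)&=Y_3(z)+\frac{Y_2(qz)}{Y_1(q^2z)}+\frac{Y_0(q^2z)}{Y_{-1}(q^3z)}+\frac1{Y_{-2}(q^4z)} .
\end{align*}
At $q=1$ these are the solutions $c_1,c_2,c_3$ of (\ref{rec}). They may be compared with the currents of the deformed Bershadsky--Polyakov algebra in \cite{Ha,BBF}. For an arbitrary Garside word, formula (\ref{step}) together with the operator $\Theta$ computes the fields $T_k$ in finitely many steps.

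\end{document}
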